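\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\GG}{\mathbb G}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\tens}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Tor}{Tor}
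\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\dom}{dom}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Integrality of $\ell^2$-Betti numbers for universal quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $\ell^2$-Betti numbers of the duals of the free unitary and free orthogonal quantum groups are integers, or infinite, for every coefficient module. In other words, these quantum groups satisfy the strong Atiyah conjecture. We also prove L\"uck approximation for them along arbitrary sequences of tracial states.
\end{abstract}

\maketitle

\section*{Introduction}

To a compact quantum group $\GG$ of Kac type and a left module $V$ over its Hopf algebra $\Pol(\GG)$ one attaches the numbers
\[
\beta_p^{(2)}(\hat\GG;V):=\dim_{L^\infty(\GG)}\Tor_p^{\Pol(\GG)}(L^\infty(\GG),V).
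\]
For $V=\CC$ they are the $\ell^2$-Betti numbers of the discrete dual $\hat\GG$ \cite{Kyed}. Those of $\hat O_n^+$ vanish \cite{Ver,CHT}, and Kyed and Raum \cite{KR} proved that $\beta_1^{(2)}(\hat U_n^+)=1$ for all $n\geq2$. The other $\ell^2$-Betti numbers of $\hat U_n^+$ were then shown to be zero \cite{BKR}, and \cite{KRVV} recovered these results, along with many more, from the representation category. All of these computations concern the trivial module, and nothing in the definition forces their outcome to be an integer.

For a torsion-free discrete group, the strong Atiyah conjecture predicts integrality for \emph{all} modules, or equivalently that the group algebra lies in a skew field of affiliated operators. Linnell \cite{Lin} proved this for free groups. Kyed and Thom \cite[Section 3]{KT} proposed the quantum version and established it when $\GG$ is coamenable and $\Pol(\GG)$ is a domain. This covers $O_2^+$, but neither $U_n^+$ for $n\geq2$ nor $O_n^+$ for $n\geq3$, and we know of no later progress on these cases. Our main theorem settles them. We write $M(\GG)$ for the algebra of operators affiliated with $L^\infty(\GG)$.

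\begin{theoremletter}\label{thm-A}
Let $\GG$ be $U_n^+$ or $O_n^+$ with $n\geq2$ or, more generally, any free quantum group of Kac type as in Definition \ref{def:free}. There is a skew field $D(\GG)$ with $\Pol(\GG)\subset D(\GG)\subset M(\GG)$, and for every $\Pol(\GG)$-module $V$ and every $p\geq0$ one has
\[
\beta_p^{(2)}(\hat\GG;V)=\dim_{D(\GG)}\Tor_p^{\Pol(\GG)}(D(\GG),V)\in\NN_0\cup\{\infty\}.
\]
Moreover, $D(\GG)$ is the universal localization of $\Pol(\GG)$ at the square matrices which are invertible over $M(\GG)$.
\end{theoremletter}

Thus every matrix over $\Pol(\GG)$ has integer von Neumann rank. In particular, the distribution of a non-scalar self-adjoint element of $\Pol(\GG)$ has no atoms; for the generators of $\Pol(O_n^+)$ this is a theorem of Banica, Collins and Zinn-Justin \cite{BCZ}, which we use. Integrality also passes to every discrete quantum subgroup of $\hat\GG$, by intersecting $D(\GG)$ with the smaller algebra of affiliated operators. This includes the duals of the quantum automorphism groups of matrix algebras, which are the second family studied in \cite{KR}.

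The last assertion of Theorem \ref{thm-A} yields an approximation theorem, of which \cite[Section 4]{KT} contains a coamenable predecessor. For a tracial state $\tau$ on $\Pol(\GG)$, let $N_\tau$ be the von Neumann algebra of its GNS representation and $\rk_\tau$ the resulting rank.

\begin{theoremletter}\label{thm-B}
Let $\GG$ be as in Theorem \ref{thm-A}, and let $(\tau_k)$ be any sequence of tracial states on $\Pol(\GG)$ converging pointwise to the Haar state $h$. Then $\rk_{\tau_k}(a)\to\rk_h(a)$ for every matrix $a$ over $\Pol(\GG)$. Hence
\[
\lim_k\ \dim_{N_{\tau_k}}\Tor_p^{\Pol(\GG)}(N_{\tau_k},V)=\beta_p^{(2)}(\hat\GG;V)
\]
whenever $V$ has a resolution by finitely generated free modules.
\end{theoremletter}

The proofs do not use the values computed in \cite{Ver,KR,BKR}. The main observation is that $\Pol(O_n^+)$ is graded by a product of two virtually free groups, and that its degree-zero part becomes locally a free algebra after inverting the generators. The work lies in showing that the Haar state sees this freeness.

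Several ideas are borrowed. Commutators with projections onto half-trees go back to Linnell \cite{Lin}, and the passage from such commutators to shrunk subspaces of linear matrices is due to Mai, Speicher and Yin \cite{MSY}. The group case of Lemma \ref{lem:pencil} is close to results of Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}. Replacing an unbounded operator which implements a derivation by bounded functions of it is a device found in \cite{Shl}. The rays in Section \ref{sec:squares} are module categories over the Temperley--Lieb category as in \cite{EO,DY}, and they play a role similar to that of the paths to infinity in \cite{Ver}. The ring theory is Cohn's.

Section 1 collects background material and Section 2 contains the proofs. A descent lemma of a purely ring-theoretic nature is proved in the appendix.

\section{Preliminaries}

\subsection{Free quantum groups}

The algebra $\Pol(U_n^+)$ is the universal $*$-algebra generated by the entries of a matrix $u$ such that $u$ and $\bar u$ are unitary \cite{Wang}. The algebra $\Pol(O_n^+)$ has self-adjoint generators $v_{ij}$ and the relations $vv^t=v^tv=1$. For even $n$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in M_n(\CC)$, the algebra $\Pol(O_J^+)$ is the quotient of $\Pol(U_n^+)$ by $u=J\bar uJ^{-1}$.

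\begin{defi}\label{def:free}
A \emph{free quantum group of Kac type} is a compact quantum group whose Hopf algebra is a finite free product of algebras $\Pol(U_n^+)$ with $n\geq1$, $\Pol(O_n^+)$ with $n\geq2$, and $\Pol(O_J^+)$.
\end{defi}

The group $O_1^+=\ZZ/2$ has to be left out, since its algebra has zero divisors. The Haar state of a free product is the free product of the Haar states \cite{Wang}. We use three more facts. Let $\mathsf U_k$ be the polynomials given by $\mathsf U_0=1$, $\mathsf U_1=x$ and $\mathsf U_{k+1}=x\mathsf U_k-\mathsf U_{k-1}$.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} The irreducible corepresentations of $O_n^+$ are indexed by $k\in\NN_0$ and have the fusion rules of $SU(2)$. The $k$-th one has character $\mathsf U_k(\sum_iv_{ii})$. It acts on the orthogonal complement in $(\CC^n)^{\tens k}$ of the tensors having $\sum_ie_i\tens e_i$ in two adjacent legs \cite{Ban96}.
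\item\label{Q2} The map $u_{ij}\mapsto zv_{ij}$ embeds $\Pol(U_n^+)$ into $\Pol(O_n^+)*\CC[z^{\pm1}]$, preserving the Haar states. For both $U_n^+$ and $O_J^+$, the Haar state of a word of even length whose letters are alternately of the form $u_{ij}^*$ and $u_{ij}$ equals that of the corresponding word in the $v_{ij}$. Indeed, the invariant vectors are spanned by the same non-crossing pairings \cite{Ban96,Ban97}.
\item\label{Q3} For $n\geq3$ the distribution of $v_{ij}$ has no atoms \cite{BCZ}.
\end{enumerate}

\subsection{Ranks}\label{sec:ranks}

For a tracial von Neumann algebra $N$, let $\U(N)$ be the algebra of affiliated operators, with its dimension function $\dim$ and matrix rank $\rk$ \cite[Chapters 6 and 8]{Luck}. Ranks do not change under trace preserving inclusions, and over a skew subfield they agree with the usual ones. A square matrix is invertible over $\U(N)$ exactly when its rank is maximal. For a matrix over $N$ this means that it is injective on $L^2(N)^m$. Any matrix $a$ over $\U(N)$ becomes bounded after left multiplication by the invertible matrix $(1+aa^*)^{-1}$.

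The functor $\U(N)\tens_N-$ is exact and preserves dimensions, and $\U(N)$ is flat over any skew subfield. So the formula in Theorem \ref{thm-A} holds for every skew field between $\Pol(\GG)$ and $M(\GG)$.

\subsection{Localization and firs}\label{sec:firs}

Let $L(\GG)$ be the universal localization of $\Pol(\GG)$ at the square matrices which are invertible over $M(\GG)$. It comes with a homomorphism $L(\GG)\to M(\GG)$, and Theorem \ref{thm-A} amounts to saying that $L(\GG)$ is a skew field. For this it suffices that the image of $\Pol(\GG)$ lies in a skew subfield of $L(\GG)$, because that subfield then contains the entries of all the adjoined inverses. By Cramer's rule \cite[Chapter 7]{Cohn06}, a square matrix over $L(\GG)$ is invertible as soon as its image over $M(\GG)$ is. We say that such a homomorphism \emph{reflects invertibility}.

An $m\times m$ matrix is \emph{full} if it is not the product of an $m\times(m-1)$ and an $(m-1)\times m$ matrix. We need the following theorems on free ideal rings (firs) \cite{Cohn95,Cohn06}. Skew fields, skew Laurent polynomial rings over skew fields, and coproducts of firs over a common skew subfield are firs. In particular, so is $\CC[F]$ for a free group $F$. The universal localization of a fir $R$ at its full matrices is a skew field $K(R)\supset R$. This gives our basic criterion.

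\begin{lem}\label{lem:criterion}
Let $R$ be a fir and $R\to L(\GG)$ a homomorphism. If every full matrix over $R$ becomes invertible over $M(\GG)$, then the image of $R$ lies in a skew subfield of $L(\GG)$. \qed
\end{lem}

Two standard reductions help to check the hypothesis.

\emph{Linearization.} The matrix $\left(\begin{smallmatrix}f&g\\-x&1\end{smallmatrix}\right)$ is invertible exactly when $f+gx$ is. For invertible $x$, the matrix $\left(\begin{smallmatrix}f&g\\-1&x\end{smallmatrix}\right)$ is invertible exactly when $f+gx^{-1}$ is. Applying this repeatedly to single entries (Higman's trick), one replaces a square matrix by one which is linear in given generators, contains none of their inverses, and is invertible over the same rings.

\emph{Doubling.} Suppose that $R=R_+\oplus R_-$ is a $\ZZ/2$-graded fir and $\CC$-algebra with an odd unit $t$. For $a=a_++a_-$, the matrix
\[
\begin{pmatrix}a_+&a_-t\\t^{-1}a_-&t^{-1}a_+t\end{pmatrix}
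\]
over $R_+$ is equivalent over $R$ to $a\oplus(a_+-a_-)$. If $a$ is full, then so is its image $a_+-a_-$ under the grading automorphism. In Lemma \ref{lem:criterion} it therefore suffices to treat matrices over $R_+$ which are invertible over $K(R)$.

\subsection{Gradings and cocycles}

From here until Proposition \ref{prop:On} we fix $n\geq3$ and write
\[
A=\Pol(O_n^+),\quad M=L^\infty(O_n^+),\quad H=L^2(O_n^+),\quad \U=M(O_n^+),\quad L=L(O_n^+).
\]
Let $W=\langle s_1,\dots,s_n\mid s_i^2=1\rangle$, and let $W^+$ be the subgroup of words of even length, which is free on $s_1s_2,\dots,s_1s_n$. Let $T$ be the Cayley tree of $W$, with edges $\{p,ps_i\}$. Setting $\deg v_{ij}=(s_i,s_j)$ grades $A$ by $W\times W$, and the homogeneous components are mutually orthogonal in $H$.

The algebra $\E=\U(M\bar\tens M^{\op})$ is a $\U$-bimodule via $aZb:=(a\tens b^{\op})Z$. It contains the Hilbert--Schmidt operators $\HS(H)=L^2(M\bar\tens M^{\op})$, with their usual $M$-bimodule structure. We write $Z\diamond e$ for the product in $\E$; the map $Z\mapsto Z\diamond e$ is a bimodule map. Given countably many $Z_i\in\E$, there are projections $e_m\to1$ such that all the $Z_i\diamond e_m$ are bounded, and so Hilbert--Schmidt. We call this \emph{cutting}.

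\begin{lem}\label{lem:bijective}
The maps $Z\mapsto Zv_{ij}^2-v_{ij}^2Z$ and $\Lambda_{ik}\colon Z\mapsto\sum_jv_{ij}Zv_{kj}$ are bijections of $\E$.
\end{lem}
\begin{proof}
The first is left multiplication by a difference of two independent variables which, by \ref{Q3}, have no atoms. The antipode identifies $M^{\op}$ with $M$ and turns the second into left multiplication by $\Delta(v_{ik})$, which has the same distribution as $v_{ik}$.
\end{proof}

All subtrees $\T\subset T$ below contain an edge, and each of their vertices is either a leaf or \emph{interior}, meaning that all its $n$ neighbours lie in $\T$. We use two kinds of quivers, whose arrows $a$ carry generators $v_a$ of $A$.

\begin{defi}
The \emph{nodes} of a subtree $\T$ are its vertices. For $q=ps_i$ in $\T$ and $1\leq j\leq n$ there is an arrow $(pq,j)$ from $p$ to $q$, carrying $v_{ij}$. A \emph{cocycle on $\T$} is a family $(\delta_{pq,j})$ in an $A$-bimodule such that
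\begin{equation}\label{eq:tree}
\sum_j\big(\delta_{p_1q,j}\,v_{kj}+v_{ij}\,\delta_{qp_2,j}\big)=0\qquad\text{whenever } q,\ p_1=qs_i,\ p_2=qs_k\in\T.
\end{equation}
\end{defi}

\begin{defi}
A \emph{window} is a product $\T\times\T'$ of finite subtrees. Its nodes are the pairs $(p,p')$ whose word lengths have even sum. There is an arrow from $(p,p')$ to each node $(ps_i,p's_j)$, carrying $v_{ij}$. A \emph{system} in a ring is a family $(x_a)$, indexed by the arrows, such that
\begin{align}
\sum_{q'\sim p'}x_{(p_1,p')(q,q')}\,x_{(q,q')(p_2,p')}&=1_{p_1=p_2}&&(p'\text{ interior},\ p_1\sim q\sim p_2),\label{eq:sys1}\\
\sum_{q\sim p}x_{(p,p_1')(q,q')}\,x_{(q,q')(p,p_2')}&=1_{p_1'=p_2'}&&(p\text{ interior},\ p_1'\sim q'\sim p_2').\label{eq:sys2}
\end{align}
The family $(v_a)$ is a system. A \emph{cocycle on the window} is a family $(\delta_a)$ in $\E$ such that $(v_a+\eps\delta_a)$ is a system in the ring $\U\oplus\eps\E$, where $\eps^2=0$.
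\end{defi}

On either kind of quiver, a \emph{pencil} is a matrix $b=b_0+\sum_ab_av_a$ with scalar coefficient matrices, whose rows and columns are labelled by nodes. We require that $b_0$ only joins rows and columns with equal labels, and that $b_a$ is supported in the rows labelled by the origin of $a$ and the columns labelled by its end. For a cocycle $\delta$ we put $\delta(b)=\sum_ab_a\delta_a$.

\section{Integrality and approximation}

We first describe the strategy. Linearization reduces invertibility questions to pencils, and a pencil $b$ is understood once we know that $\langle\delta(b)\xi,\eta\rangle=0$ for all $\xi\in\ker b$, all $\eta\in\ker b^*$ and sufficiently many cocycles $\delta$. In Section \ref{sec:tree} we prove this for Hilbert--Schmidt cocycles on a tree, by averaging over the quantum group. In Section \ref{sec:squares} we deduce it for all cocycles on a window, by extending them along rays. Cocycles on a window are abundant, because its relations can be solved one square at a time, and in Section \ref{sec:zero} this produces a skew field containing the degree-zero part of $A$. We then adjoin the two grading groups in Section \ref{sec:On}, and pass to free products and to $U_n^+$ in Section \ref{sec:Un}.

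\subsection{Cocycles on a tree}\label{sec:tree}

\begin{lem}\label{lem:extend}
Every $\E$-valued cocycle on a subtree $\T$ extends to $T$.
\end{lem}
\begin{proof}
It suffices to extend across one leaf $q$. Put $p_i=qs_i$ and assume, after renumbering, that $p_1\in\T$. For $\Xi\in M_n(\E)$ set
\[
\delta_{p_iq,j}=\sum_k\Xi_{ik}v_{kj},\qquad\delta_{qp_i,j}=-\sum_kv_{kj}\Xi_{ki}.
\]
Then \eqref{eq:tree} holds at $q$. The given values for $i=1$ prescribe the first row and the first column of $\Xi$, and the two prescriptions for $\Xi_{11}$ agree by \eqref{eq:tree}. With $\Phi_{ik}=\Lambda_{ik}\Xi_{ik}$, the remaining condition at $p_i$ reads $\sum_k(\Phi_{ik}-\Phi_{ki})=0$. It holds for $i=1$ by assumption.

By Lemma \ref{lem:bijective} we may choose $\Phi_{ik}$ freely for $i,k\geq2$. Take $\Phi_{i2}=\Phi_{1i}-\Phi_{i1}$ for $i\geq3$, and let the others be zero. The condition then holds for $i\geq3$. It follows for $i=2$, since the $n$ left hand sides add up to zero.
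\end{proof}

\begin{prop}\label{prop:tree}
Let $X$ be a $*$-representation of $A$ which is a multiple of $H$, and let $\delta$ be an $\HS(X)$-valued cocycle on a finite subtree. If $b$ is a pencil on this subtree and $\xi\in\ker b$, $\eta\in\ker b^*$ have entries in $X$, then $\langle\delta(b)\xi,\eta\rangle=0$.
\end{prop}
\begin{proof}
Write $\delta$ as a matrix over $\HS(H)$. Each entry is a cocycle, so we may assume that $X=H$. By Lemma \ref{lem:extend} and cutting, we may also assume that $\delta$ is an $\HS(H)$-valued cocycle on all of $T$.

Consider the tensor product $\mathcal K=A\tens\CC^n\tens A$ of unitary right $A$-comodules. The family $(\delta_{pq,j})_j$ is the same thing as the functional
\[
\delta_{pq}\colon\zeta\tens e_j\tens\zeta'\mapsto\langle\delta_{pq,j}\zeta',\zeta^*\rangle
\]
on $\mathcal K$, which is bounded for the $L^2$-norm. Equation \eqref{eq:tree} says that $\delta_{p_1q}\circ\varphi_k+\delta_{qp_2}\circ\psi_i=0$, where
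\[
\varphi_k(\zeta\tens\zeta')=\sum_j\zeta\tens e_j\tens v_{kj}\zeta',\qquad\psi_i(\zeta\tens\zeta')=\sum_j\zeta v_{ij}\tens e_j\tens\zeta'.
\]
These are comodule maps, because $\sum_je_j\tens v_{kj}$ and $\sum_jv_{ij}\tens e_j$ are invariant vectors. Composing all the $\delta_{pq}$ with the projection onto one isotypic component of $\mathcal K$ therefore gives a cocycle. These cocycles sum to $\delta$ in the Hilbert--Schmidt norm. So we may assume that all $\delta_{pq}$ are supported on the $l$-th isotypic component, for a fixed $l$.

For $p\in T$, define a linear map from the free algebra on the $v_{ij}$ to $B(H)$ by
\[
\delta_p(v_{i_1j_1}\cdots v_{i_mj_m})=\sum_{r=1}^mv_{i_1j_1}\cdots v_{i_{r-1}j_{r-1}}\,\delta_{p_{r-1}p_r,j_r}\,v_{i_{r+1}j_{r+1}}\cdots v_{i_mj_m},
\]
where $p_r=ps_{i_1}\cdots s_{i_r}$. The defining relations of $A$ are homogeneous in the first grading, and every $\delta_p$ annihilates them. For $vv^t=1$ this is \eqref{eq:tree}. For $v^tv=1$ it follows because a one-sided inverse of a first order perturbation of $v$ is two-sided. Thus $\delta_p$ is defined on $A$. The operators $D_p\colon A\to H$ given by $D_pc=\delta_p(c)1$ satisfy
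\begin{equation}\label{eq:inner}
D_pv_{ij}-v_{ij}D_q=\delta_{pq,j}\qquad(q=ps_i).
\end{equation}

We claim that $D_p$ is closable. Send a word to the sum over $r$ of the tensors $(\text{prefix})\tens e_{j_r}\tens(\text{suffix})$, each placed in a copy of $\mathcal K$ indexed by $p_{r-1}p_r$. This is a comodule map on the free algebra, since the right coaction does not change the indices $i_r$. By the fusion rules, $\langle D_pc,c'\rangle=0$ whenever $c$ and $c'$ lie in isotypic components $k$ and $k'$ of $A$ with $|k-k'|>l$. These components are finite dimensional, so $A\subset\dom D_p^*$, which proves the claim.

Now let $\mathbb D_p=\left(\begin{smallmatrix}0&D_p^*\\\overline{D_p}&0\end{smallmatrix}\right)$, a self-adjoint operator on $H\oplus H$. By \eqref{eq:inner} and its adjoint, $v_{ij}$ maps $\dom\mathbb D_q$ into $\dom\mathbb D_p$, and
\[
\mathbb D_pv_{ij}-v_{ij}\mathbb D_q=\begin{pmatrix}0&-\delta_{qp,j}^*\\\delta_{pq,j}&0\end{pmatrix}.
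\]
Let $\mathbb D$ and $\mathbb D'$ be the direct sums of the $\mathbb D_p$ over the row labels and the column labels of $b$. Then $C=\mathbb Db-b\mathbb D'$ is bounded. For real $t\neq0$, the resolvents $R_t=(1+it\mathbb D)^{-1}$ and $R_t'=(1+it\mathbb D')^{-1}$ satisfy $bR_t'-R_tb=itR_tCR_t'$. Hence $\langle R_tCR_t'(\xi,0),(0,\eta)\rangle=0$. Letting $t\to0$ gives $\langle\delta(b)\xi,\eta\rangle=0$.
\end{proof}

\subsection{Cocycles on a product of two trees}\label{sec:squares}

\begin{prop}\label{prop:window}
Let $\delta$ be a cocycle on a window $\T\times\T'$. There are projections $e_m\to1$ such that $\delta\diamond e_m$ is $\HS(H)$-valued and
\[
\langle(\delta\diamond e_m)(b)\xi,\eta\rangle=0
\]
for every pencil $b$ on the window and all $\xi\in\ker b$, $\eta\in\ker b^*$ with entries in $H$.
\end{prop}
\begin{proof}
We attach a ray to each leaf of $\T'$ and turn $\delta$ into a cocycle on $\T$. For pairs $(p,p')$ which are not nodes, we read $\delta_{(p,p')(q,q')}$ as zero.

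\emph{Step 1: the rays.} Let $d_0=d_1=1$, $d_{r+1}=nd_r-d_{r-1}$ and $\kappa_r=d_{r-1}/d_r$. Fix a leaf $\ell_1$ of $\T'$, with neighbour $\ell_0=\ell_1s_{j_0}$. There are Hilbert spaces $Y_r$ of dimension $d_r$ and maps $y_{r,j}\colon Y_r\to Y_{r+1}$, with $Y_0=Y_1=\CC$ and $y_{0,j}=1_{j=j_0}$, such that
\begin{gather}
\sum_jy_{r,j}y_{r,j}^*=1,\qquad\sum_jy_{r,j}^*y_{r,j}=\kappa_{r+1}^{-1}\qquad(r\geq0),\label{eq:y1}\\
y_{r,j}^*y_{r,k}+\kappa_r\,y_{r-1,j}y_{r-1,k}^*=1_{j=k},\qquad\sum_jy_{r,j}y_{r-1,j}=0\qquad(r\geq1).\label{eq:y2}
\end{gather}
Indeed, the column $\kappa_r^{1/2}(y_{r-1,j})_j$ is an isometry $Y_{r-1}\to\CC^n\tens Y_r$. Let $Y_{r+1}$ be the orthogonal complement of its range, and let the row $(y_{r,j})_j$ be the projection onto $Y_{r+1}$. Note that $y_{1,j_0}=0$.

Let $\mathcal Y$ be the direct sum of $\ell^2(\T')$ and the spaces $Y_r\tens\bar Y_r$, $r\geq2$, of all the leaves. We identify $Y_r\tens\bar Y_r$ with $\CC\ell_r$ for $r=0,1$. Let $S_j$ send $p'\in\T'$ to $p's_j$ if this vertex lies in $\T'$, and to zero otherwise. By \eqref{eq:y1} and \eqref{eq:y2}, the formula
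\[
\sigma(v_{kj})=1_{k=j}\,S_j+\sum_{\text{leaves}}\sum_{r\geq1}\kappa_{r+1}^{1/2}\big(y_{r,k}\tens\bar y_{r,j}+y_{r,k}^*\tens\bar y_{r,j}^*\big)
\]
defines a $*$-representation of $A$ on $\mathcal Y$. Let $A$ act on $X=H\tens\mathcal Y$ through the comultiplication. This representation $\pi$ is a multiple of $H$ by Fell's absorption principle. With $w_{r,i}=\sum_kv_{ik}\tens y_{r,k}$ we have
\[
\pi(v_{ij})=v_{ij}\tens S_j+\sum_{\text{leaves}}\sum_{r\geq1}\kappa_{r+1}^{1/2}\big(w_{r,i}\tens\bar y_{r,j}+w_{r,i}^*\tens\bar y_{r,j}^*\big).
\]

\emph{Step 2: extension along a ray.} Put $\W_r=\ell^2(W)\tens H\tens Y_r$, and let $Q_q$ be the projection onto the fibre over $q\in W$. An operator has \emph{type $i$} if it maps the fibre over each $q$ to the fibre over $qs_i$. Let $t_{r,i}\colon\W_r\to\W_{r+1}$ be the operator of type $i$ acting by $w_{r,i}$ on every fibre. Since $v$ is orthogonal, the $t_{r,i}$ satisfy \eqref{eq:y1} and \eqref{eq:y2} as well. We construct operators $\beta_{r,i}\colon\W_r\to\W_{r+1}$ and $\gamma_{r,i}\colon\W_{r+1}\to\W_r$ of type $i$ with
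\begin{gather}
\sum_i(\beta_{r,i}t_{r,i}^*+t_{r,i}\gamma_{r,i})=0,\qquad\sum_i(\gamma_{r,i}t_{r,i}+t_{r,i}^*\beta_{r,i})=0\qquad(r\geq0),\label{eq:c}\\
\gamma_{r,i}t_{r,k}+t_{r,i}^*\beta_{r,k}+\kappa_r(\beta_{r-1,i}t_{r-1,k}^*+t_{r-1,i}\gamma_{r-1,k})=0\qquad(r\geq1).\label{eq:d}
\end{gather}
We write $\beta_r(p,q)$ and $\gamma_r(p,q)$ for the entries of $\beta_{r,i}$ and $\gamma_{r,i}$ at $q=ps_i$.

For neighbours $p,q\in\T$, put $\beta_0(p,q)=\delta_{(p,\ell_1)(q,\ell_0)}$ and $\gamma_0(p,q)=\delta_{(p,\ell_0)(q,\ell_1)}$. By \eqref{eq:sys2}, equations \eqref{eq:c} with $r=0$ hold at the interior vertices of $\T$. At a leaf $p$, choose $q=ps_i\notin\T$ and put
\[
\beta_0(p,q)=Zv_{ij_0},\qquad\gamma_0(q,p)=-v_{ij_0}Z.
\]
This contributes nothing to the equations at $q$. It adds $Zv_{ij_0}^2-v_{ij_0}^2Z$ to the first equation at $p$, which can therefore be solved by Lemma \ref{lem:bijective}. The second equation is solved in the same way, with $\beta$ and $\gamma$ interchanged. All other entries are zero.

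So far finitely many elements of $\E$ are involved. We choose the projections $e_m$ by cutting all of them together with $\delta$, and from now on we write $\delta,\beta_0,\gamma_0$ for their products with a fixed $e_m$. In particular $\beta_{0,i}$ and $\gamma_{0,i}$ are Hilbert--Schmidt.

For $r\geq1$ consider the rows and columns
\[
t=(t_{r,k})_k,\quad I=\kappa_r^{1/2}(t_{r-1,i})_i,\quad\dot I=\kappa_r^{1/2}(\beta_{r-1,i})_i,\quad\dot I'=\kappa_r^{1/2}(\gamma_{r-1,k})_k,
\]
where $t$ and $\dot I'$ are rows. Define the row $\beta_r=-t\dot II^*$ and the column $\gamma_r=-I\dot I't^*$. We have $t^*t=1-II^*$, and $\dot I'I+I^*\dot I=0$ by \eqref{eq:c} for $r-1$. Hence $\gamma_rt+t^*\beta_r=-I\dot I'-\dot II^*$, which is \eqref{eq:d}. The first equation of \eqref{eq:c} follows from $tI=0$. The second follows by summing \eqref{eq:d} over $i=k$ and using the first one for $r-1$.

\emph{Step 3: decay.} We claim that for all $q$ and $i$
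\begin{equation}\label{eq:decay}
\sum_rd_r\big(\|\beta_{r,i}Q_q\|_2^2+\|\gamma_{r,i}Q_q\|_2^2\big)<\infty,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The $\gamma_{r,i}^*$ obey the same recursion as the $\beta_{r,i}$, so it suffices to treat $\beta$. The operator $B_r=\sum_it_{r,i}\beta_{r-1,i}$ preserves fibres, and
\[
\beta_{r,k}=-\kappa_rB_rt_{r-1,k}^*,\qquad B_{r+1}=-\kappa_r\sum_kt_{r+1,k}B_rt_{r-1,k}^*.
\]
Thus $\|\beta_{r,k}Q_q\|_2\leq\|B_rQ_{qs_k}\|_2$, and $B_{r+1}=\pm d_r^{-1}V_r'(1\tens B_1)V_r^*$. Here $V_r'$ is a coisometry, and $V_r\colon(\CC^n)^{\tens r}\tens\W_0\to\W_r$ is the coisometry
\[
e_{i_r}\tens\dots\tens e_{i_1}\tens\zeta\longmapsto t_{r-1,i_r}\cdots t_{0,i_1}\zeta.
\]
By \eqref{eq:y2} we have $V_r^*V_r\leq P_r\tens1$, where $P_r$ projects onto the subspace described in \ref{Q1}. Let $\Pi_g$ project onto the span of the basis tensors with $s_{i_1}\cdots s_{i_r}=g$. It commutes with $P_r$, and $Q_qV_r=V_r\sum_p\Pi_{p^{-1}q}\tens Q_p$. Therefore
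\[
\|B_{r+1}Q_q\|_2^2\leq d_r^{-2}\sum_p\Tr(P_r\Pi_{p^{-1}q})\,\|B_1Q_p\|_2^2.
\]
Apply the homomorphism $v_{ij}\mapsto1_{i=j}\,s_i$ to the character in \ref{Q1}. It shows that $\Tr(P_r\Pi_g)$ is a coefficient of $\mathsf U_r(s_1+\dots+s_n)\in\CC[W]$. By Kesten's theorem $s_1+\dots+s_n$ has norm $2\sqrt{n-1}$ on $\ell^2(W)$. So this coefficient is at most $\mathsf U_r(2\sqrt{n-1})\leq(r+1)\vartheta^r$, where $\vartheta>1$ and $\vartheta+\vartheta^{-1}=2\sqrt{n-1}$. On the other hand $d_r$ is comparable to $\theta^r$, where $\theta>1$ and $\theta+\theta^{-1}=n$. Since $n\geq3$, we have $\vartheta<\theta$, and \eqref{eq:decay} follows.

\emph{Step 4: conclusion.} Let $E_{p'q'}$ be the matrix units of $\ell^2(\T')$. For neighbours $p,q\in\T$ define an operator on $X$ by
\[
\hat\delta_{pq,j}=\sum_{\substack{p',q'\in\T'\\q'=p's_j}}\delta_{(p,p')(q,q')}\tens E_{p'q'}+\sum_{\text{leaves}}\sum_{r\geq1}\kappa_{r+1}^{1/2}\big(\beta_r(p,q)\tens\bar y_{r,j}+\gamma_r(p,q)\tens\bar y_{r,j}^*\big).
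\]
It is Hilbert--Schmidt by \eqref{eq:decay}, because $\kappa_{r+1}\sum_j\|y_{r,j}\|_2^2=d_r$. Insert $\hat\delta$ and $\pi(v)$ into the left hand side of \eqref{eq:tree}, and carry out the sum over $j$ using \eqref{eq:y1} and \eqref{eq:y2}. The result is block diagonal. Its block at an interior vertex of $\T'$ vanishes by \eqref{eq:sys1}, and its block at $Y_r\tens\bar Y_r$, $r\geq1$, vanishes by \eqref{eq:d}. So $\hat\delta$ is a cocycle on $\T$.

Given $b$, let $\hat b$ be the pencil on $\T$ obtained by forgetting the second coordinates of the labels and replacing the arrow from $(p,p')$ to $(q,p's_j)$ by $(pq,j)$. Form $\hat\xi$ by tensoring each entry of $\xi$ with the second coordinate of its label, and form $\hat\eta$ in the same way. Since $y_{1,j_0}=0$, the ray terms of $\pi(v_{ij})$ and $\hat\delta_{pq,j}$ vanish on $H\tens q'$ whenever $q'$ and $q's_j$ both lie in $\T'$. Hence $\hat b\hat\xi=0$, $\hat b^*\hat\eta=0$ and $\langle\hat\delta(\hat b)\hat\xi,\hat\eta\rangle=\langle\delta(b)\xi,\eta\rangle$. This number is zero by Proposition \ref{prop:tree}.
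\end{proof}

\subsection{The part of degree zero}\label{sec:zero}

Fix $\omega=(s_{i_0},s_{j_0})$. In this section $\T$ and $\T'$ are the balls of a common radius around the \emph{root edges} $\{1,s_{i_0}\}$ and $\{1,s_{j_0}\}$. Left multiplication by $\omega$ acts freely on the nodes of the window and preserves the $v_a$.

\begin{lem}\label{lem:shelling}
There is an $\omega$-invariant set $\X$ of arrows, connecting all nodes and increasing with the radius, which has the following property. If $S\to S'$ is a ring homomorphism reflecting invertibility and $(x'_a)$ is a system of units in $S'$, then any choice of preimages $x_a\in S$ for $a\in\X$ extends to a system in $S$ lifting $(x'_a)$.
\end{lem}
\begin{proof}
A \emph{square} is a product of two edges, and it carries two opposite arrows. At each interior vertex of a tree, the edge leading towards the root edge, or the root edge itself, is called \emph{inner}, and the other $n-1$ edges are \emph{outer}. We treat the squares in steps. In each step some arrows are declared free, which means that they are put in $\X$, and the others are solved for. The given system obeys the same formulas, so the solutions lift it. In particular they are units.

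\emph{The root square.} Both of its arrows are free.

\emph{The root walls.} Take the interior vertices $p'$ of $\T'$ in order of distance from the root edge. Add the $n-1$ products of the root edge of $\T$ with the outer edges at $p'$. There is one new relation, of the form $\sum_{\nu'}x_{\nu\nu'}x_{\nu'\nu}=1$. All new arrows are free except one $x_{\nu'\nu}$, for which we solve. Then do the same with $\T$ and $\T'$ interchanged.

Next take the pairs $(p,p')$ of interior vertices in order of total distance from the root edges, and add the $(n-1)^2$ products of their outer edges. The $n^2$ squares at $(p,p')$ form an array whose first row and first column, given by the inner edges, have already been treated.

\emph{The pair is a node $\nu$.} The relations say that all rows and columns of the array $(x_{\nu\nu'}x_{\nu'\nu})_{\nu'}$ sum to $1$, and this is known for the first row and column. All new arrows $x_{\nu\nu'}$ are free, and so are their opposites in an $(n-2)\times(n-2)$ block. The line sums then determine the rest of the array, and so the remaining $x_{\nu'\nu}$. The one surplus condition holds because the row sums and the column sums have the same total.

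\emph{The pair is not a node.} The arrows from the nodes $(q,p')$ to the nodes $(p,q')$, and their opposites, form $n\times n$ matrices
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}\tilde a&\tilde c\\\tilde b&\tilde d\end{pmatrix}.
\]
The relations say that these are mutually inverse. Only the $(n-1)\times(n-1)$ blocks $d$ and $\tilde d$ are new, and we know that $a\tilde a+b\tilde b=1=\tilde aa+\tilde cc$. Let the upper left $(n-2)\times(n-2)$ block of $\tilde d$ be free. We solve
\[
b\tilde d=-a\tilde c,\qquad\tilde dc=-\tilde ba
\]
by using the first $n-2$ components of the first equation to fill the last row, and then the second equation to fill the last column. The last component of the first equation follows, since $(b\tilde d+a\tilde c)c=-b\tilde ba+a\tilde cc=0$. In $S'$ the block $\tilde d$ is the inverse of a Schur complement, so $\tilde d$ is invertible over $S$. Put $d=\tilde d^{-1}+ca^{-1}b$. Then the first matrix times the second is $1$, by direct multiplication. The first matrix is invertible because its image is, so the two are mutually inverse.

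Every relation has now been imposed, and every new node was joined to an older one by a free arrow. If all choices are made according to the order of $s_1,\dots,s_n$, then $\X$ is $\omega$-invariant and increases with the radius.
\end{proof}

\begin{lem}\label{lem:shrunk}
Let $b$ be an $m\times m$ pencil involving only arrows of $\X$. If $b$ is not invertible over $\U$, there are subspaces $Q,Q'\subset\CC^m$ with $\dim Q'<\dim Q$ such that $b_0Q\subset Q'$ and $b_aQ\subset Q'$ for all $a$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:shelling} to $\U\oplus\eps\E\to\U$. It gives a cocycle on the window which equals a given rank one operator $\theta$ on one arrow $a\in\X$ and vanishes on the rest of $\X$. Letting $e_m\to1$ in Proposition \ref{prop:window}, we obtain
\begin{equation}\label{eq:rankone}
\langle c_a\theta\xi,\eta\rangle=0\qquad(\xi\in\ker c,\ \eta\in\ker c^*)
\end{equation}
for every pencil $c$ in the arrows of $\X$.

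Consider the vectors $(\langle\xi_k,\zeta\rangle)_k\in\CC^m$ with $\xi\in\ker b$ and $\zeta\in H$. Let $Q$ be spanned by their components belonging to the individual labels. The restriction $c$ of $b$ to $Q\tens H$ is again a pencil, and $\ker c=\ker b$. If $\eta$ is orthogonal to the range of $c$, then by \eqref{eq:rankone} it is orthogonal to every $b_aQ\tens H$, and therefore also to $b_0Q\tens H$. So the range of $c$ is dense in $Q'\tens H$, where $Q'=b_0Q+\sum_ab_aQ$. Comparing von Neumann dimensions gives $\dim Q'=\dim Q-\dim_M\ker b<\dim Q$.
\end{proof}

By \ref{Q3} the $v_{ij}$ are units of $L$. Each formal word in the $v_{ij}^{\pm1}$ thus has a value in $L$ and a degree in
\[
\Gamma=\{(g,g')\in W\times W\mid g\text{ and }g'\text{ have lengths of equal parity}\}.
\]
Call a subgroup $\Omega\leq\Gamma$ \emph{good} if the values of all words with degree in $\Omega$ lie in a skew subfield of $L$. In that case let $D_\Omega$ be the smallest such subfield containing $\CC$. Subgroups of good groups are good.

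\begin{prop}\label{prop:zero}
The subgroup $\{1,\omega\}$ is good.
\end{prop}
\begin{proof}
Let $F$ be the fundamental group of the graph $\X/\omega$ at the class of $(1,1)$, and let $F_+$ be the fundamental group of $\X$, which has index two in $F$. We evaluate a path by multiplying the $v_a$ along it, taking the inverse when an arrow is traversed backwards. This gives a homomorphism $\CC[F]\to L$, and we check the hypothesis of Lemma \ref{lem:criterion}.

By doubling, it suffices to consider a matrix over $\CC[F_+]$ which is invertible over $K=K(\CC[F])$. Its entries are combinations of closed paths in $\X$, so linearization turns it into a pencil $b$ in the arrows of $\X$. Choose a spanning tree of $\X/\omega$; it assigns to each arrow $a\in\X$ an element of $F$. Substituting these elements for the $v_a$ makes $b$ invertible over $K$. This rules out subspaces as in Lemma \ref{lem:shrunk}, so $b$ is invertible over $\U$. Hence the image of $\CC[F]$ generates a skew subfield $D$ of $L$.

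For a node $\nu$, let $g_\nu$ be the value of the path in the spanning tree from the base point to the class of $\nu$. The elements $x'_{\nu\nu'}=g_\nu v_{\nu\nu'}g_{\nu'}^{-1}$ form a system of units in $L$, and $x'_a\in D$ for $a\in\X$. Lemma \ref{lem:shelling}, applied to the inclusion $D\subset L$, shows that all the $x'_a$ lie in $D$. A word of degree $1$ or $\omega$ traces a path from $(1,1)$ to $(1,1)$ or to $\omega$. If the path stays in the window, its value is a product of elements $(x_a')^{\pm1}$ and so lies in $D$. The skew fields $D$ increase with the radius, and their union contains all such values.
\end{proof}

\subsection{The skew field of $O_n^+$}\label{sec:On}

The next lemma is stated for general algebras, since it will also serve for $O_J^+$.

\begin{lem}\label{lem:pencil}
Let $N\subset N'$ be tracial von Neumann algebras, and let $w_1,\dots,w_k\in N'$ be unitaries normalizing $N$. Assume that the spaces $Nw_g$, for $g$ in the free group on $k$ generators $g_1,\dots,g_k$, are mutually orthogonal. Let $R$ be a ring generated by a skew field $D$, units $f_1,\dots,f_k$ normalizing $D$, and their inverses. Let $R\to\U(N')$ be a homomorphism sending $D$ into $\U(N)$ and $f_i$ into $\U(N)w_i$. If a square matrix over $R$ becomes invertible under some homomorphism from $R$ to a skew field $K$, then it becomes invertible over $\U(N')$.
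\end{lem}
\begin{proof}
We may assume that $N$ and the $w_i$ generate $N'$, so that $L^2(N')=\bigoplus_gL^2(N)w_g$. Let $e$ be the projection onto $L^2(N)$, and let $P_i$ project onto the summands for which the reduced word $g$ ends in the letter $g_i$. Then $P_i$ commutes with $N$, and $P_iw_l-w_lP_i=1_{i=l}\,w_ie$. So if $c=c_0+\sum_ic_iw_i$ has coefficient matrices over $N$, then
\begin{equation}\label{eq:halftree}
\langle c_iw_ie\xi,\eta\rangle=\langle(P_ic-cP_i)\xi,\eta\rangle=0\qquad(\xi\in\ker c,\ \eta\in\ker c^*).
\end{equation}

By linearization, our matrix has the form $a=a_0+\sum_ia_if_i$ with $a_i\in M_m(D)$. Suppose that it is not invertible over $\U(N')$. Multiplying it on the left by an invertible matrix over $\U(N)$, we get $b=b_0+\sum_ib_iw_i$ with $b_i\in M_m(N)$ and $\ker b\neq0$. Let $q\in M_m(N)$ be the projection onto the closure of $e(\ker b)\subset L^2(N)^m$. Since $\ker b$ is a right $N'$-module, $q$ acts as the identity on it. Hence $\rk(bq)=\rk q-\dim\ker b<\rk q$.

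Apply \eqref{eq:halftree} to $c=bq$, with $\xi\in\ker b$. Every $\eta\in\ker c^*$ is orthogonal to $b_iw_iqL^2(N)^m$. As $\ker c^*$ is a right $N'$-module, $\eta$ is orthogonal to the whole range of $b_iw_iq$ for each $i$, and then also to the range of $b_0q$. Therefore
\[
\rk(a_0q,a_1f_1q,\dots,a_kf_kq)=\rk(b_0q,b_1w_1q,\dots,b_kw_kq)=\rk(bq)<\rk q.
\]
Put $f_0=1$ and $\varphi_i(x)=a_if_ixf_i^{-1}$ for $x\in\U(N)^m$. We have shown that the $\varphi_i$ map $q\,\U(N)^m$ into a common submodule of smaller dimension. By Lemma \ref{lem:descent} there are subspaces $S,S'\subset D^m$ with $\dim S'<\dim S$ and $\varphi_i(S)\subset S'$ for all $i$. But then $a$ maps $SK\subset K^m$ into $S'K$, so it is not invertible over $K$.
\end{proof}

\begin{lem}\label{lem:step}
Let $\Omega$ be a normal subgroup of $\Omega'\leq\Gamma$, and let $\omega_1,\dots,\omega_n\in\Omega'$ be such that $s_i\mapsto\omega_i\Omega$ defines an isomorphism $W\cong\Omega'/\Omega$. If each $\langle\Omega,\omega_i\rangle$ is good, then so is $\Omega'$.
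\end{lem}
\begin{proof}
Let $N\subset M$ be the von Neumann algebra generated by the homogeneous elements with degree in $\Omega$. In the polar decomposition of $v_{ij}$, the unitary part has degree $(s_i,s_j)$ and the absolute value has trivial degree. So the image in $\U$ of a word of degree $\omega'\in\Omega'$ is the product of a unit of $\U(N)$ and a unitary of degree $\omega'$, and this unitary normalizes $N$. In particular $D=D_\Omega$ is mapped into $\U(N)$.

Let $t_i\in L$ be the value of a word of degree $\omega_i$. Then $t_i$ normalizes $D$, $t_i^2\in D$ and $t_i\notin D$. The ring $E_i=D\oplus Dt_i$ lies in a skew field and is finite dimensional over $D$, so it is a skew field. The coproduct $R$ of $E_1,\dots,E_n$ over $D$ is therefore a fir. It is $\ZZ/2$-graded with the $t_i$ odd, and its image in $L$ contains the values of all words with degree in $\Omega'$.

The even part $R_+$ is generated by $D$ and the elements $(t_1t_i)^{\pm1}$, $i\geq2$. The degrees of the $t_1t_i$ freely generate $W^+\subset\Omega'/\Omega$, so Lemma \ref{lem:pencil} applies to $R_+$, with $K=K(R)$. Doubling and Lemma \ref{lem:criterion} finish the proof.
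\end{proof}

\begin{prop}\label{prop:On}
For every $n\geq2$, the ring $L(O_n^+)$ is a skew field.
\end{prop}
\begin{proof}
Let $n\geq3$. By Proposition \ref{prop:zero}, each $\langle(s_i,s_j)\rangle$ is good. Lemma \ref{lem:step}, with $\Omega$ trivial and $\omega_i=(s_i,s_j)$, shows that $\Omega_j=\langle(s_1,s_j),\dots,(s_n,s_j)\rangle$ is good for each $j$. Now take $\Omega=W^+\times1$, $\Omega'=\Gamma$ and $\omega_j=(s_1,s_j)$. Then $\langle\Omega,\omega_j\rangle=\Omega_j$, so $\Gamma$ is good, and the image of $A$ lies in a skew subfield of $L$.

The quantum group $O_2^+$ is coamenable, and $\Pol(O_2^+)$ is a domain \cite[Appendix]{KR}. By \cite[Theorem 3.4]{KT}, this algebra is an Ore domain whose field of fractions embeds in $M(O_2^+)$. That field is $L(O_2^+)$.
\end{proof}

\subsection{Free products and the skew field of $U_n^+$}\label{sec:Un}

\begin{lem}\label{lem:freeprod}
Let $N=N_1*N_2$ be a tracial free product, and let $D_i\subset\U(N_i)$ be skew subfields containing $\CC$. If a square matrix over $D_1*_\CC D_2$ becomes invertible under some homomorphism to a skew field, then it becomes invertible over $\U(N)$.
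\end{lem}
\begin{proof}
By linearization the matrix is $a_1+a_2$ with $a_i$ over $D_i$, and we may replace it by $\left(\begin{smallmatrix}a_1&1\\a_2&-1\end{smallmatrix}\right)$. So consider an $m\times m$ matrix $a=\binom{\alpha_1}{\alpha_2}$ with $\alpha_i$ over $D_i$, and suppose that it is not invertible over $\U(N)$. To compute ranks, we may assume that $\alpha_i$ is a matrix over $N_i$.

Let $e$ be the projection of $L^2(N)$ onto $\CC1$, and let $P$ project onto the reduced words whose last letter comes from $N_2$. Then $P$ commutes with $N_1$, and $P+e$ commutes with $N_2$. Put $Q=e(\ker a)\subset\CC^m$, and let $B$ be a scalar matrix whose columns form a basis of $Q$. Since $\ker a$ is a right $N$-module, it lies in $Q\tens L^2(N)$. Hence $\rk(aB)<\dim Q$, and $e(\ker aB)=\CC^{\dim Q}$. For $\xi\in\ker aB$ and $\eta=(\eta_1,\eta_2)\in\ker(aB)^*$ we have
\[
0=\langle P\alpha_1B\xi,\eta_1\rangle+\langle(P+e)\alpha_2B\xi,\eta_2\rangle=\langle aBP\xi,\eta\rangle+\langle\alpha_2Be\xi,\eta_2\rangle=\langle\alpha_2Be\xi,\eta_2\rangle.
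\]
By right $N$-invariance, $\eta_2$ is orthogonal to the range of $\alpha_2B$, and then $\eta_1$ is orthogonal to the range of $\alpha_1B$. Thus $\rk(\alpha_1B)+\rk(\alpha_2B)=\rk(aB)<\dim Q$. The two ranks on the left are ranks over $D_1$ and $D_2$. So $aB$ has rank less than $\dim Q$ over every skew field, and $a$ is never invertible over one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
By Sections \ref{sec:ranks} and \ref{sec:firs}, we have to show that $L(\GG)$ is a skew field. If this holds for $\GG_1$ and $\GG_2$, then it holds for their free product: apply Lemmas \ref{lem:freeprod} and \ref{lem:criterion} to the fir $L(\GG_1)*_\CC L(\GG_2)$. We have $L(U_1^+)=\CC(z)$, and Proposition \ref{prop:On} covers $O_n^+$. It remains to treat $\GG=U_n^+$ and $\GG=O_J^+$ for $n\geq2$.

Put $D=L(O_n^+)$, and let $D_\ev\subset D$ be the skew subfield generated by $\CC$ and the products $v_{ij}v_{kl}$. By \ref{Q2}, the $*$-homomorphism
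\[
\Pol(O_n^+)\to M_2(\Pol(\GG)),\qquad v_{ij}\mapsto\begin{pmatrix}0&u_{ij}^*\\u_{ij}&0\end{pmatrix},
\]
preserves the normalized traces. It therefore extends to $D\to M_2(L(\GG))$. The extension sends $D_\ev$ to diagonal matrices, and the upper left corner is an embedding $D_\ev\to L(\GG)$ with $v_{ij}v_{kl}\mapsto u_{ij}^*u_{kl}$. In particular the $u_{ij}$ are units of $L(\GG)$.

\emph{Case 1: $\GG=U_n^+$.} Map the fir $R=D_\ev*_\CC\CC[z^{\pm1}]$ to $L(\GG)$ by $z\mapsto u_{11}$. The image contains $u_{ij}=u_{11}(u_{11}^*u_{11})^{-1}u_{11}^*u_{ij}$ and $u_{ij}^*=(u_{ij}^*u_{11})u_{11}^{-1}$. Put $R'=D*_\CC\CC[z^{\pm1}]$ and $N=L^\infty(O_n^+)*L^\infty(S^1)$. Both $K(R)$ and $K(R')$ contain $\CC(z)$. So by Lemma \ref{lem:freeprod}, full matrices over $R$, and also those over $R'$, become invertible over $\U(N)$.

Let $a$ be full over $R$. Being invertible over $\U(N)$, it is full over $R'$. Its image under the automorphism of $R'$ which fixes $D$ and sends $z$ to $zv_{11}$ is then also full, and hence invertible over $\U(N)$. By \ref{Q2} this image is the image of $a$ over $M(U_n^+)\subset\U(N)$. Lemma \ref{lem:criterion} applies.

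\emph{Case 2: $\GG=O_J^+$.} Each $u_{ij}$ is, up to sign, the adjoint of another entry of $u$. So all words of even length in the $u_{ij}^{\pm1}$ lie in the image of $D_\ev$. Grade $\Pol(\GG)$ by $\ZZ$, giving $u_{ij}$ degree $1$ for $j\leq n/2$ and degree $-1$ otherwise. Words of degree zero have even length, so together with $\CC$ they generate a skew subfield $D_0\subset L(\GG)$, which is normalized by $u_{11}$. The corresponding skew Laurent polynomial ring over $D_0$ maps onto a subring of $L(\GG)$ containing the image of $\Pol(\GG)$. Lemma \ref{lem:pencil} applies with $k=1$, with $N$ the degree-zero part of $L^\infty(\GG)$ and with $w_1$ the unitary part of $u_{11}$. Lemma \ref{lem:criterion} completes the proof.
\end{proof}

\subsection{Approximation}

\begin{proof}[Proof of Theorem \ref{thm-B}]
For a matrix $a$ over $\Pol(\GG)$, the spectral measures of $a^*a$ with respect to the $\tau_k$ have uniformly bounded supports and converging moments. They converge weakly, so $\liminf_k\rk_{\tau_k}(a)\geq\rk_h(a)$. In particular, if $a$ is an $m\times m$ matrix which is invertible over $M(\GG)$, then $\rk_{\tau_k}(a)\to m$.

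Let $S$ be the quotient of $\prod_k\U(N_{\tau_k})$ by the ideal of sequences whose ranks tend to zero. A matrix $a$ as in the last sentence becomes invertible over $S$, an inverse being given by its partial inverses. By Theorem \ref{thm-A}, the map $\Pol(\GG)\to S$ extends to $D(\GG)$.

Now let $a$ be arbitrary, of rank $r=\rk_h(a)$. Over $D(\GG)$ we can write $a=P(1_r\oplus0)P'$ with $P$ and $P'$ invertible. The same identity holds over $S$, and representatives of invertible matrices over $S$ have asymptotically maximal rank. Hence $\rk_{\tau_k}(a)\to r$. The assertion about $\Tor$ follows by applying this to the differentials of the resolution.
\end{proof}

\begin{rem}
Theorem \ref{thm-A} does not say which integer occurs for a given module. For the trivial module over $\Pol(U_n^+)$ the values are those of \cite{KR,BKR}. We do not know whether $\beta_1^{(2)}(\hat U_n^+;V)=\dim V$ for every finite dimensional module $V$ which is not unitarizable. Quantum groups with torsion, such as the quantum permutation groups, are not covered here.
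\end{rem}

\appendix
\section{}

We show that a shrunk submodule over an algebra of affiliated operators descends to any skew subfield over which the maps are defined. The argument is that of the Harder--Narasimhan filtration \cite{HN}.

\begin{lem}\label{lem:descent}
Let $N$ be a tracial von Neumann algebra and $D$ a skew subfield of $\U=\U(N)$. Let $\varphi_i(x)=a_i\theta_i(x)$ for $x\in\U^m$, where $a_i\in M_m(D)$ and $\theta_i$ is a rank preserving automorphism of $\U$ with $\theta_i(D)=D$. Suppose that $Q,Q'\subset\U^m$ are finitely generated right submodules with $\dim Q'<\dim Q$ and $\varphi_i(Q)\subset Q'$ for all $i$. Then there are right subspaces $S,S'\subset D^m$ with $\dim S'<\dim S$ and $\varphi_i(S)\subset S'$ for all $i$.
\end{lem}
\begin{proof}
For a subspace $S\subset D^m$ and $\lambda\in[0,1]$ put
\[
\mu_\lambda(S)=\dim(Q\cap S\U)-\lambda\dim S.
\]
Since $\U$ is flat over $D$ and dimension is additive,
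\[
\mu_\lambda(S_1+S_2)+\mu_\lambda(S_1\cap S_2)\geq\mu_\lambda(S_1)+\mu_\lambda(S_2).
\]
The function $\psi(\lambda)=\sup_S\mu_\lambda(S)$ has the form $\max_{0\leq j\leq m}(c_j-\lambda j)$, where $c_j$ is the supremum of $\dim(Q\cap S\U)$ over the subspaces of dimension $j$. It satisfies $\psi(0)=\dim Q$ and $\psi(1)=0$.

For all but finitely many $\lambda$ the maximum is attained at a single $j$, and $\psi'(\lambda)=-j$. Fix such a $\lambda$. If $\mu_\lambda(S_1)$ and $\mu_\lambda(S_2)$ are close enough to $\psi(\lambda)$, then so are the values at $S_1+S_2$ and $S_1\cap S_2$. All four spaces then have dimension $j$, and so $S_1=S_2$. Thus $\mu_\lambda$ has a unique maximizer $S_\lambda$, and
\[
\dim Q=\int_0^1\dim S_\lambda\,d\lambda.
\]
Define $\mu'_\lambda$ and $S'_\lambda$ in the same way from $Q'$. Since $\dim Q'<\dim Q$, there is a $\lambda$ for which $S=S_\lambda$ and $S'=S'_\lambda$ are both defined and $\dim S'<\dim S$.

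Fix $\varphi=\varphi_i$, and put $S_0=S\cap\varphi^{-1}(S')$ and $S''=S'+\varphi(S)$. Then $\varphi$ induces a semilinear bijection $S/S_0\to S''/S'$. By flatness it also induces a semilinear injection
\[
(Q\cap S\U)/(Q\cap S_0\U)\longrightarrow(Q'\cap S''\U)/(Q'\cap S'\U).
\]
Therefore $\mu_\lambda(S)-\mu_\lambda(S_0)\leq\mu'_\lambda(S'')-\mu'_\lambda(S')\leq0$. Uniqueness of the maximizer gives $S_0=S$, which means that $\varphi(S)\subset S'$.
\end{proof}

\end{document}
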